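\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Hm}{{\mathcal H}^{n-1}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eproof}{\hfill$\Box$\par\vskip 10pt}

\title{Nodal sets of clamped and free plates in $C^1$ domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the nodal sets of eigenfunctions of the bi-Laplacian in a
bounded domain of $\R^n$, $n\ge2$, with clamped or free boundary. If the
boundary is $C^1$, or Lipschitz with small local constant, we prove that
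the nodal set of an eigenfunction with eigenvalue $\lambda^4\ge1$ has
measure at most $C\lambda$. This order is sharp. The buckling problem is
covered as well. The main tool is a pair of Carleman estimates whose
weights differ by a power of the distance to the boundary.
\end{abstract}

\section{Introduction}\label{sec1}

Let $\Omega$ be a bounded connected Lipschitz domain in $\R^n$, $n\ge2$.
We regard it as a thin plate with Poisson ratio $\mu\in(-\frac1{n-1},1)$.
Put $V(\Omega)=H^2_0(\Omega)$ if the plate is clamped and
$V(\Omega)=H^2(\Omega)$ if it is free. Given $a,b\in\R$, we consider
real-valued $u\in V(\Omega)$ such that
\begin{equation}\label{weak}
\int_\Omega\big[(1-\mu)\nabla^2u:\nabla^2\zeta+\mu\,\Delta u\,\Delta\zeta
-(a+b)\nabla u\cdot\nabla\zeta+ab\,u\zeta\big]\,dx=0
\end{equation}
for all $\zeta\in V(\Omega)$. In particular,
\begin{equation*}
Lu:=(\Delta+a)(\Delta+b)u=0\quad\text{in }\Omega .
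\end{equation*}
The choice $a=-b=\lambda^2$ gives the vibrating plate
$\Delta^2u=\lambda^4u$, whose nodal sets $Z(u)=\{x\in\Omega:u(x)=0\}$ are
the Chladni figures. The choice $a=\lambda^2$, $b=0$ gives the buckling
problem. How large can $Z(u)$ be, in terms of $\lambda$, when
$\partial\Omega$ is not analytic?

We recall what is known. For $-\Delta u=\lambda^2u$ on a closed manifold,
Yau \cite{yau} conjectured that $\Hm(Z(u))$ is comparable to $\lambda$.
Donnelly and Fefferman proved this in the analytic case \cite{df1}, and
also for analytic manifolds with boundary \cite{df2}. Logunov \cite{lo}
obtained a polynomial upper bound for smooth metrics. Logunov,
Malinnikova, Nadirashvili and Nazarov \cite{lmnn} then proved the bound
$C\lambda$ for Dirichlet eigenfunctions of the Laplacian in Euclidean
$C^1$ domains. For equations of higher order, Kukavica \cite{ku} obtained
the sharp upper bound for regular elliptic problems with analytic
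coefficients and boundary. Lin and Zhu \cite{lz} treated the clamped
plate, buckling and related problems in analytic domains, and Tian and
Yang \cite{ty} considered biharmonic eigenfunctions in smooth piecewise
analytic domains. All of these higher order results use the analyticity
of the boundary.

Two ingredients of \cite{lmnn} are missing for plates: a monotone
frequency function and the maximum principle. Quantitative unique
continuation at the boundary is itself delicate for $\Delta^2$.
Alessandrini, Rosset and Vessella \cite{arv} proved an optimal
three-sphere inequality at a clamped $C^{6,\alpha}$ boundary in the plane,
using a conformal map. To our knowledge, the bound $C\lambda$ has been
open for both clamped and free plates even in general $C^\infty$ planar
domains. We prove it in all dimensions, under the same assumption on the
boundary as in \cite{lmnn}.

Call $\Omega$ \emph{$\eta$-flat} if near each boundary point, after a
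rigid motion, it coincides with $\{x_n>g(x')\}$, where $g$ has Lipschitz
constant at most $\eta$. A $C^1$ domain is $\eta$-flat for every $\eta>0$.

\begin{theorem}\label{main}
There is $\eta_0>0$, depending only on $n$ and $\mu$, with the following
property. Let $\Omega$ be $\eta_0$-flat, let $\lambda\ge1$ and
$|a|,|b|\le\lambda^2$, and let $u$ be a nontrivial solution of
\eqref{weak}, either clamped or free. Then
\begin{equation*}
\Hm(Z(u))\le C\lambda ,
\end{equation*}
where $C$ depends only on $\Omega$ and $\mu$.
\end{theorem}

\begin{remark}\rm
The order $\lambda$ is attained. Let $f(t)=t^{1-n/2}J_{n/2-1}(t)$ and
$h(t)=t^{1-n/2}I_{n/2-1}(t)$. The radial eigenfunctions of the clamped
unit ball are $f(\lambda|x|)-f(\lambda)h(\lambda|x|)/h(\lambda)$. The
second term is exponentially small for $|x|\le\frac12$, so there are at
least $c\lambda$ nodal spheres in $\frac14<|x|<\frac12$ when $\lambda$ is
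large.
\end{remark}

Our starting point is the method of Lin, Uhlmann and Wang \cite{luw} for
the stationary Navier-Stokes equations. They pass to a triangular system
of second order equations for the velocity and the vorticity, rescale, and
combine two Carleman estimates whose weights are shifted against each
other. We do the same with $u$ and $(\Delta+b)u$, but we shift the weights
by a power of the distance to the boundary. The resulting estimate loses
nothing in a thin boundary layer, so the layer can be absorbed by a
compactness argument. This shows that the doubling index is almost
monotone, and replaces the frequency function. We then follow the
subdivision scheme of \cite{lo,lmnn}; see also Tolsa \cite{to}. In place
of the maximum principle we use two classes of boundary profiles that are
preserved when one passes to smaller scales.

Section~\ref{sec2} contains the reduced system and the Carleman estimates.
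Interior and boundary estimates are given in Section~\ref{sec3}. We study
the doubling index in Section~\ref{sec4} and the nodal set in boundary
cubes in Section~\ref{sec5}. Theorem~\ref{main} is proved in
Section~\ref{sec6}.

\section{Reduced system and Carleman estimates}\label{sec2}

Sections~\ref{sec2}--\ref{sec5} are local. Let $g:\R^{n-1}\to\R$ have
Lipschitz constant at most $\eta$, with $g(0)=0$. Put
$\Omega_g=\{x_n>g(x')\}$ and $\Gamma=\partial\Omega_g$. Functions on
$\Omega_g$ are extended by zero, and $\|\cdot\|_E$ denotes the norm of
$L^2(E)$. We write $B_r=B_r(0)$ and $B_r^+=B_r\cap\{x_n>0\}$.

We call $u\in L^2(B)$ a \emph{solution in the ball $B$ with parameter
$\lambda\ge0$} if $|a|,|b|\le\lambda^2$, if $\chi u\in V(\Omega_g)$ for
all $\chi\in C_0^\infty(B)$, and if \eqref{weak} holds on $\Omega_g$ for
all $\zeta\in V(\Omega_g)$ with compact support in $B$. For $y\in\Gamma$,
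the function
\begin{equation*}
u^{y,r}(z)=u(y+rz)
\end{equation*}
is then a solution with parameter $\lambda r$, for a graph with the same
Lipschitz constant. A solution with $g=0$ and $\lambda=0$ is called
\emph{flat}.

Constants may depend on $n$, $\mu$ and the parameters fixed in each
statement, but never on $u,g,a,b,\lambda$ or on the large parameter
$\tau$. We shall decrease $\eta$ finitely many times. This does not affect
constants chosen earlier.

In $\Omega_g$ the equation is equivalent to the triangular system
\begin{equation}\label{system}
\begin{cases}
(\Delta+a)q=0,\\
(\Delta+b)u=q.
\end{cases}
\end{equation}
No boundary condition is available for $q$, so our Carleman estimates will
be applied away from $\Gamma$.

We use a regularized distance as in \cite{lie}. Let $g_t$ be a standard
mollification of $g$ at scale $t$. Then $|g_t-g|\le C\eta t$, and the
derivatives of order $j\ge1$ of $(x',t)\mapsto g_t(x')$ are bounded by
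$C_j\eta t^{1-j}$. For small $\eta$ the equation $x_n=d+g_d(x')$ therefore
defines a smooth function $d>0$ on $\Omega_g$, and
\begin{equation}\label{dist}
|x_n-g(x')-d|\le C\eta d,\quad |\nabla d-e_n|\le C\eta,\quad
|\nabla^jd|\le C\eta d^{1-j}\ \ (2\le j\le4).
\end{equation}
Fix $\delta\in(0,1]$, $s\in\R$ and $0<r_-<r_+$, and put
\begin{equation*}
x_0=se_n,\quad \rho=|x-x_0|,\quad
\varphi=\varphi(\rho)=\frac{\rho^{-\delta}-1}{\delta},\quad
\cA=\{r_-<\rho<r_+\}.
\end{equation*}

\begin{lemma}\label{carl}
Let $m\in\{0,1,2\}$, and assume $s>0$ if $m\ne0$. There are $M\ge3$, $C$
and $\eta>0$ such that
\begin{equation*}
\tau\big\|(\tau^{1/2}+md^{-1})\,d^{-m}e^{\tau\varphi}w\big\|
\le C\big\|d^{-m}e^{\tau\varphi}(\Delta+a)w\big\|
\end{equation*}
whenever $|a|\le\lambda^2$, $\tau\ge M^2(1+\lambda)$ and
$w\in C_0^\infty(\cA\cap\{d>M/\tau\})$.
\end{lemma}

\pf The constants $c,c_1,C$ in this proof do not depend on $M$. Put
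$\Phi=\tau\varphi-m\log d$ and $v=e^\Phi w$. Then
$e^\Phi(\Delta+a)w=Sv+S'v$, where
\begin{equation*}
S=\Delta+|\nabla\Phi|^2+a,\qquad S'=-2\nabla\Phi\cdot\nabla-\Delta\Phi .
\end{equation*}
Integration by parts gives
\begin{equation}\label{comm}
2\int Sv\,S'v=4\int\big[\nabla^2\Phi(\nabla v,\nabla v)
+\nabla^2\Phi(\nabla\Phi,\nabla\Phi)v^2\big]-\int(\Delta^2\Phi)v^2 .
\end{equation}
Write $\vartheta=\rho^{-\delta-2}$ and $e=(x-x_0)/\rho$. We have
$\nabla\varphi=-\vartheta(x-x_0)$ and
\begin{equation*}
\nabla^2\Phi=\tau\vartheta\big((2+\delta)e\otimes e-I\big)
+md^{-2}\nabla d\otimes\nabla d-md^{-1}\nabla^2d .
\end{equation*}
On the support of $w$ we have $|\nabla\Phi-\tau\nabla\varphi|\le C\tau/M$.
Thus, for large $M$, $|\nabla\Phi|$ is comparable to $\tau$, and the first
term of $\nabla^2\Phi$ contributes at least
$\tau\vartheta(1+\delta-C/M)|\nabla\Phi|^2$ to
$\nabla^2\Phi(\nabla\Phi,\nabla\Phi)$.

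Suppose $m\ne0$. Where $d\le s/4$ we have $x_n\le s/2$ if $\eta$ is small,
and hence $\partial_n\varphi=\vartheta(s-x_n)\ge c$. By \eqref{dist},
$(\nabla d\cdot\nabla\Phi)^2\ge4c_1|\nabla\Phi|^2$ there, for some
$c_1>0$. Where $d>s/4$ we have $md^{-2}\le C\tau/M^2$. Finally,
$|\nabla^2d|\le c_1d^{-1}$ for small $\eta$.

Put $\beta=\tau\vartheta+c_1md^{-2}$. For all three values of $m$ and
large $M$, we conclude that
\begin{equation*}
\nabla^2\Phi\ge-\beta I,\qquad
\nabla^2\Phi(\nabla\Phi,\nabla\Phi)\ge\beta|\nabla\Phi|^2+c\beta\tau^2 .
\end{equation*}
Moreover,
\begin{equation*}
\int\beta\big(|\nabla\Phi|^2v^2-|\nabla v|^2\big)
=\int\beta v\,Sv-\int\big(a\beta+\tfrac12\Delta\beta\big)v^2 .
\end{equation*}
We insert these relations in \eqref{comm} and use
$\|Sv\|^2+4\int\beta v\,Sv\ge-4\|\beta v\|^2$. The result is
\begin{equation*}
\|Sv+S'v\|^2\ge\int\big(4c\beta\tau^2-4\beta^2-4a\beta-2\Delta\beta
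-\Delta^2\Phi\big)v^2 .
\end{equation*}
Now $\beta+|a|\le C\tau^2/M^2$, and by \eqref{dist}
\begin{equation*}
|\Delta\beta|+|\Delta^2\Phi|\le C(\tau+md^{-4})\le C\beta\tau^2/M^2 .
\end{equation*}
For large $M$ we obtain $\tau^2\int\beta v^2\le C\|Sv+S'v\|^2$, as
required. \eproof

We apply Lemma~\ref{carl} to the two operators in \eqref{system}, that is,
to $w$ with $\Delta+b$ and to $(\Delta+b)w$ with $\Delta+a$. Taking $m=0$
both times gives the first estimate below. Taking $m=2$ for $w$ and $m=1$
for $(\Delta+b)w$ gives the second.

\begin{lemma}\label{carl2}
There are $M\ge3$, $C$ and $\eta>0$ such that for $|a|,|b|\le\lambda^2$,
$\tau\ge M^2(1+\lambda)$ and $w\in C_0^\infty(\cA\cap\{d>M/\tau\})$,
\begin{equation}\label{c0}
\tau^3\|e^{\tau\varphi}w\|\le C\|e^{\tau\varphi}Lw\| .
\end{equation}
If $s>0$, then also
\begin{equation}\label{c1}
\|(\tau d)^{-3}e^{\tau\varphi}w\|
\le C\tau^{-4}\|(\tau d)^{-1}e^{\tau\varphi}Lw\| .
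\end{equation}
\end{lemma}

\section{Interior and boundary estimates}\label{sec3}

If $Lu=0$ in $B_r(x)$ and $\lambda r\le1$, interior regularity gives
\begin{equation}\label{int}
|\nabla^ju(x)|\le C_jr^{-j-n/2}\|u\|_{B_r(x)} .
\end{equation}
Let $\tau\ge1+\lambda$, and let $\chi$ be a cut-off function with
$|\nabla^j\chi|\le C\tau^j$ for $j\le4$. Suppose that the
$1/\tau$-neighborhood $E$ of ${\rm supp}\,\nabla\chi$ lies in
$\Omega_g\cap\cA$. Since $e^{\tau\varphi}$ varies by a bounded factor on
balls of radius $1/\tau$ in $\cA$, \eqref{int} implies, for a solution
$u$,
\begin{equation}\label{cut}
\|e^{\tau\varphi}L(\chi u)\|\le C\tau^4\|e^{\tau\varphi}u\|_E .
\end{equation}

The next lemma is the classical argument of Donnelly and Fefferman. We use
the following result \cite[Proposition~6.7]{df1}. If $F$ is holomorphic in
$\{|z|<2\}\subset{\mathbb C}^n$, real at real points, and
$\sup|F|\le e^\alpha|F(0)|$ with $\alpha>1$ and $F(0)\ne0$, then
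\begin{equation}\label{df}
\Hm\big(\{x\in\R^n:|x|<1/20,\ F(x)=0\}\big)\le C\alpha .
\end{equation}

\begin{lemma}\label{anal}
Let $O$ be a connected open set, $K\subset O$ a compact set and
$B\Subset O$ a ball. There are $C$ and $\theta\in(0,1)$, depending on
these sets, such that every nontrivial $u\in L^2(O)$ with $Lu=0$ in $O$
satisfies
\begin{align}
\|u\|_K&\le e^{C(1+\lambda)}\|u\|_B^\theta\|u\|_O^{1-\theta},\label{prop}\\
\Hm(Z(u)\cap K)&\le C\Big(1+\lambda+\log\frac{\|u\|_O}{\|u\|_B}\Big).
\label{zeros}
\end{align}
\end{lemma}

\pf We may assume that $K$ is connected and contains $B$, and that
$\|u\|_O=1$. The derivatives of $u$ solve the same equation. Using
\eqref{int} $j$ times with $r=c/(j+\lambda)$, we find that the derivatives
of order $j$ are bounded near $K$ by
\begin{equation*}
C^{j+1}(1+\lambda)^{n/2}(j+\lambda)^j\le C^{j}j!\,e^{C(1+\lambda)} .
\end{equation*}
So $u$ extends holomorphically to a fixed complex neighborhood of $K$,
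where $|u|\le e^{C(1+\lambda)}$. Let $B'$ be a real ball of small fixed
radius centered in $K$. The two-constants theorem, applied in one variable
at a time along a chain of polydiscs, gives
\begin{equation*}
\sup_K|u|\le e^{C(1+\lambda)}\big(\sup_{B'}|u|\big)^\theta .
\end{equation*}
Taking $B'$ concentric with $B$ and using \eqref{int}, we get
\eqref{prop}. The same inequality shows that every $B'$ contains a point
where $|u|\ge e^{-C(1+\lambda)}\|u\|_B^{1/\theta}$. Cover $K$ by finitely
many such balls and apply \eqref{df}, rescaled about these points. This
gives \eqref{zeros}. \eproof

We turn to the boundary. The range of $\mu$ guarantees that
$(1-\mu)|X|^2+\mu({\rm tr}\,X)^2\ge c|X|^2$ for symmetric matrices $X$.
By the regularity theory of coercive variational problems \cite{ag}, a
flat solution $v$ in $B_1$ is smooth up to the flat boundary, and
\begin{equation}\label{flatreg}
\sup_{B_{1/2}^+}|\nabla^jv|\le C_j\|v\|_{B_1} .
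\end{equation}
It is biharmonic. With $\Delta'=\Delta-\partial_n^2$, its boundary
conditions on $\{z_n=0\}$ are
\begin{align}
&v=\partial_nv=0&&\text{(clamped)},\label{bc1}\\
&\Delta v-(1-\mu)\Delta'v=\partial_n\big(\Delta v+(1-\mu)\Delta'v\big)=0
&&\text{(free)}.\label{bc2}
\end{align}

\begin{lemma}\label{compact}
Let $u_j$ be solutions in $B_R$, bounded in $L^2(B_R)$, whose Lipschitz
constants $\eta_j$ and parameters $\lambda_j$ tend to zero. Then a
subsequence converges to a flat solution in $B_R$. The convergence holds
in $L^2(B_r)$ for every $r<R$, and locally uniformly in $B_R^+$.
\end{lemma}

\pf Let $\Omega_j$ be the domain of $u_j$. Fix $R/2\le r<r''<R$ and put
$G_t=\Omega_j\cap B_t$. For $r\le t<t'\le r''$, test \eqref{weak} with
$\chi^4u_j$, where $\chi$ is a cut-off between $B_t$ and $B_{t'}$. This
gives
\begin{equation*}
\|\nabla^2u_j\|_{G_t}\le C(t'-t)^{-1}\|\nabla u_j\|_{G_{t'}}
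+C(t'-t)^{-2}\|u_j\|_{G_{t'}} .
\end{equation*}
The domains $G_{t'}$ are uniformly Lipschitz, so
$\|\nabla f\|\le\ve\|\nabla^2f\|+C\ve^{-1}\|f\|$ holds on them for small
$\ve$. Hence
\begin{equation*}
\|\nabla^2u_j\|_{G_t}\le\tfrac12\|\nabla^2u_j\|_{G_{t'}}+C(t'-t)^{-2}.
\end{equation*}
Iteration in the radius shows that $u_j$ is bounded in $H^2(G_r)$.

Extend $u_j$ to a bounded sequence in $H^2(B_r)$, by zero in the clamped
case and by Stein's extension theorem \cite{st} in the free case. A
subsequence converges weakly in $H^2(B_r)$ and strongly in $L^2(B_r)$.
The indicator functions of $\Omega_j$ converge almost everywhere to that
of the upper half-space. We can therefore pass to the limit in
\eqref{weak}, with $\zeta\in C_0^\infty(B_r^+)$ in the clamped case and
$\zeta\in C_0^\infty(B_r)$ in the free case. In the clamped case the limit
vanishes in the lower half-ball. A diagonal argument and \eqref{int}
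finish the proof. \eproof

The following Liouville theorem plays the part that the Lopatinskii
condition has in the Carleman estimates of \cite{lr,lzo} for smooth
boundaries. The auxiliary harmonic functions in its proof are of the kind
used in reflection formulas for biharmonic functions \cite{du}.

\begin{lemma}\label{liou}
Let $\xi\in\R^n$ with $\xi_n>0$, and let $v$ be a flat solution in every
ball. If $(1+|z|)^{-n-3}e^{\xi\cdot z}v\in L^2(\R^n_+)$, then $v=0$.
\end{lemma}

\pf Call a smooth function on $\overline{\R^n_+}$ admissible if each of
its derivatives is bounded by a polynomial times $e^{-\xi\cdot z}$. By
\eqref{int} and \eqref{flatreg}, $v$ is admissible.

We first claim that an admissible harmonic function $h$ which vanishes on
$\{z_n=0\}$ is zero. Extend $h$ oddly to a harmonic function on $\R^n$,
and put
\begin{equation*}
Y(z',t)=e^{\xi'\cdot z'}\int_\R h(z',z_n)e^{-itz_n}\,dz_n .
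\end{equation*}
Since $\xi_n>0$, the function $Y$ is real analytic in $t$. It is
polynomially bounded in $z'$ and solves $(\nabla'-\xi')^2Y=t^2Y$. At the
frequency $\omega\in\R^{n-1}$, the symbol of $(\nabla'-\xi')^2-t^2$ has
real part $|\xi'|^2-|\omega|^2-t^2$. Hence $Y=0$ for $|t|>|\xi'|$, and
then for all $t$. This proves the claim.

Put $q=\Delta v$, which is harmonic. In the clamped case,
$h=\partial_nv-\frac12z_nq$ is harmonic and vanishes on the boundary, so
$h=0$. By \eqref{bc1}, $\partial_nh=\frac12q$ on the boundary. The claim
now gives $q=0$, and then $v=0$.

In the free case, $h=q-(1-\mu)(\Delta'v+\frac12z_n\partial_nq)$ is
harmonic. It vanishes on the boundary by the first condition in
\eqref{bc2}, so $h=0$. By the second condition,
$\partial_nh=\frac12(3+\mu)\partial_nq$ on the boundary. The claim gives
$\partial_nq=0$, and so $q=0$ by the decay in $z_n$. Now $h=0$ means
$\Delta'v=0$. Thus $\partial_n^2v=0$, and the decay forces $v=0$. \eproof

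\begin{lemma}\label{layer}
Given $R,\ve>0$ and a compact set $\Xi\subset\{\xi_n>0\}$, there are
$K>R$ and $\eta>0$ such that
\begin{equation*}
\|u\|_{B_R}\le\ve\big\|(1+|z|)^{-n-3}e^{\xi\cdot z}u\big\|_{B_K}
\end{equation*}
for every $\xi\in\Xi$ and every solution $u$ in $B_K$ with parameter at
most $\eta$.
\end{lemma}

\pf Otherwise there are counterexamples $u_j$ with $K_j\to\infty$,
$\eta_j\to0$ and $\xi_j\to\xi\in\Xi$, for which the weighted norm on the
right equals $1$ and $\|u_j\|_{B_R}>\ve$. By Lemma~\ref{compact}, a
subsequence converges in $L^2_{loc}$ to a flat solution $v$ with
$\|v\|_{B_R}\ge\ve$. By Fatou's lemma, $v$ satisfies the hypothesis of
Lemma~\ref{liou}. This is a contradiction. \eproof

\section{Three-ball inequalities and the doubling index}\label{sec4}

As in \cite{kn,to}, we place the center $x_0$ inside the domain. The
weight then increases as one moves inward from $\Gamma$.

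\begin{lemma}\label{three}
Let $s>0$, $\delta\in(0,1]$, $r_1>0$ and $r_1+\delta\le r_2\le r_3$, with
$s+r_3+\delta\le4$. There are $C$ and $\eta>0$ such that, for every
solution $u$ in $B_4$ and every $\tau\ge C(1+\lambda)$,
\begin{equation*}
e^{\tau\varphi(r_2)}\|u\|_{B_{r_2}(x_0)}\le C\tau^3\Big(
e^{\tau\varphi(r_1)}\|u\|_{B_{r_1+\delta}(x_0)}
+e^{\tau\varphi(r_3)}\|u\|_{B_{r_3+\delta}(x_0)}\Big).
\end{equation*}
\end{lemma}

\pf Take $\cA=\{r_1<\rho<r_3+\delta\}$, and let $M$ be as in
Lemma~\ref{carl2}. Define
\begin{align*}
\Sigma&=\{r_1<\rho<r_1+\delta\}\cup\{r_3<\rho<r_3+\delta\},\\
E&=\{x\in(\Omega_g\cap\cA)\setminus\Sigma:\ d<4M/\tau\},\\
Y&=\big\|(1+\tau d)^{-3}e^{\tau\varphi}u\big\|_{\Omega_g\cap\cA}.
\end{align*}
Let $\chi=\chi_1(\rho)\chi_2(\tau d/M)$. Here $\chi_1$ equals $1$ on
$[r_1+\frac\delta2,r_3+\frac\delta2]$ and is supported in
$[r_1+\frac\delta4,r_3+\frac{3\delta}4]$, while $\chi_2$ equals $0$ on
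$[0,2]$ and $1$ on $[3,\infty)$. By \eqref{dist},
$|\nabla^j\chi|\le C\tau^j$ for $j\le4$. For large $\tau$, the set
$E\cup\Sigma$ contains the $1/\tau$-neighborhood of
${\rm supp}\,\nabla\chi$, and also all points of $\Omega_g\cap\cA$ where
$\chi\ne1$. Applying \eqref{c1} to $\chi u$ and using \eqref{cut}, we get
\begin{equation}\label{Y}
Y\le C\|e^{\tau\varphi}u\|_E+C\|e^{\tau\varphi}u\|_\Sigma .
\end{equation}
No power of $\tau$ appears in \eqref{Y}. This is what allows us to absorb
the first term.

Let $\{y\}$ be a maximal $1/\tau$-separated set of points of
$\Gamma\cap\cA$ at distance at least $\delta/2$ from $\partial\cA$. For
large $\tau$, the balls $B_{R/\tau}(y)$ with $R=6M$ cover $E$. If $\eta$
is small, then $y_n\le s/2$, so the vectors $\xi=\nabla\varphi(y)$ lie in
a fixed compact set $\Xi\subset\{\xi_n>0\}$.

Given $\ve>0$, take $K$ and $\eta$ from Lemma~\ref{layer}. Let
$\tau/(1+\lambda)$ be so large that $\lambda/\tau\le\eta$, that
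$K/\tau<\delta/2$, and that
\begin{equation*}
|\tau\varphi(y+z/\tau)-\tau\varphi(y)-\xi\cdot z|\le1
\quad\text{for }|z|\le K .
\end{equation*}
Lemma~\ref{layer}, applied to $u^{y,1/\tau}$, gives
\begin{equation*}
\|e^{\tau\varphi}u\|_{B_{R/\tau}(y)}\le
C\ve\big\|(1+\tau|x-y|)^{-n-3}e^{\tau\varphi}u\big\|_{\cA},
\end{equation*}
where $C$ is independent of $\ve$ and $K$. Since $|x-y|\ge d(x)/2$ and the
points $y$ are separated,
\begin{equation*}
\sum_y(1+\tau|x-y|)^{-2n-6}\le C(1+\tau d(x))^{-6}.
\end{equation*}
Squaring and summing over $y$, we find
$\|e^{\tau\varphi}u\|_E\le C\ve Y$. With $\ve$ small and fixed, \eqref{Y}
becomes $Y\le C\|e^{\tau\varphi}u\|_\Sigma$. The lemma follows, since
$\varphi$ is decreasing and $1+\tau d\le C\tau$ in $\Omega_g\cap\cA$.
\eproof

We shall optimize in $\tau$ as follows. Let $\alpha_1,\alpha_2>0$ and
$0<X_1\le X_3$, and suppose that
$X_2\le C(e^{\alpha_1\tau}X_1+e^{-\alpha_2\tau}X_3)$ for all
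$\tau\ge\tau_0\ge0$. The choice
$\tau=\tau_0+(\alpha_1+\alpha_2)^{-1}\log(X_3/X_1)$ gives
\begin{equation}\label{opt}
X_2\le2Ce^{\alpha_1\tau_0}X_1^\theta X_3^{1-\theta},\qquad
\theta=\frac{\alpha_2}{\alpha_1+\alpha_2}.
\end{equation}

From now on $u$ is nontrivial. For $x\in\Gamma$ put
\begin{equation*}
H(x,r)=\|u\|_{B_r(x)},\qquad N(x,r)=\log_2\frac{H(x,2r)}{H(x,r)} .
\end{equation*}
Note that $H(x,r)>0$, because $u$ is analytic in $\Omega_g$.

\begin{lemma}\label{mono}
Let $\ve>0$ and let $k\ge1$ be an integer. There are $C$ and $\eta>0$ such
that, for $x\in\Gamma$ and $u$ a solution in $B_{2r}(x)$,
\begin{equation}\label{am}
N(x,2^{-i}r)\le(1+\ve)N(x,r)+C(1+\lambda r),\qquad 0\le i\le k .
\end{equation}
There are also $C$, $\eta>0$ and $\theta\in(0,1)$ such that, for $u$ a
solution in $B_{4r}(x)$,
\begin{equation}\label{inout}
H(x,r)\le e^{C(1+\lambda r)}\|u\|_{B_{r/2}(x+re_n)}^\theta\,
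H(x,4r)^{1-\theta}.
\end{equation}
\end{lemma}

\pf Apply Lemma~\ref{three} with $s=\delta$ small, $r_1=1-2\delta$,
$r_2=2+\delta$ and $r_3=4-2\delta$. Since $\tau^3\le Ce^{\delta\tau}$, we
may use \eqref{opt} with
\begin{equation*}
\alpha_1=\varphi(r_1)-\varphi(r_2)+\delta,\qquad
\alpha_2=\varphi(r_2)-\varphi(r_3)-\delta .
\end{equation*}
This gives $H(0,2)\le e^{C(1+\lambda)}H(0,1)^\theta H(0,4)^{1-\theta}$,
that is,
\begin{equation*}
N(0,1)\le\frac{\alpha_1}{\alpha_2}N(0,2)+C(1+\lambda).
\end{equation*}
Both $\alpha_1$ and $\alpha_2$ tend to $\log2$ as $\delta\to0$. Choose
$\delta$ with $(\alpha_1/\alpha_2)^k\le1+\ve$. Then \eqref{am} follows by
rescaling and iteration. For \eqref{inout}, use Lemma~\ref{three} and
\eqref{opt} with $s=1$, $\delta=r_1=\frac14$, $r_2=2$ and
$r_3=\frac{11}4$, and rescale. \eproof

Fix a number $A=2^{k_1}\ge4\sqrt n$ with $k_1$ an integer. The next lemma
propagates smallness out of a boundary layer, with an exponent that does
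not depend on the thickness of the layer.

\begin{lemma}\label{cauchy}
There is an absolute constant $\theta\in(0,1)$ with the following
property. For every integer $k\ge1$ there are $C_k$ and $\eta>0$ such that
every solution in $B_A$ satisfies
\begin{equation*}
H(0,\tfrac1{16})\le e^{C_k(1+\lambda)}\|u\|_{T_k}^\theta H(0,A)^{1-\theta},
\end{equation*}
where $T_k=\{x:\ x'\in[-\frac12,\frac12]^{n-1},\ 0<x_n-g(x')<2^{-k}\}$.
\end{lemma}

\pf Take $s=-\frac18$, $\delta=1$ and
$\cA=\{\frac1{16}<\rho<\frac7{16}\}$. For small $\eta$, every point of
$\Omega_g$ with $\rho<\frac7{16}$ lies in $\cA$. Also
$B_{1/16}\subset\{\rho<\frac3{16}\}$. Let $\chi=\chi_1(\rho)\chi_2(2^kd)$,
where $\chi_1$ equals $1$ on $[0,\frac5{16}]$ and $0$ on
$[\frac38,\infty)$, and $\chi_2$ equals $0$ on $[0,\frac14]$ and $1$ on
$[\frac12,\infty)$. The points of $\Omega_g\cap B_{1/16}$ where $\chi\ne1$
belong to $T_k$. For $\tau\ge C_k(1+\lambda)$, \eqref{c0} and \eqref{cut}
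therefore give
\begin{equation*}
e^{\tau\varphi(3/16)}H(0,\tfrac1{16})\le C_k\tau\Big(
e^{\tau\varphi(1/16)}\|u\|_{T_k}+e^{\tau\varphi(1/4)}H(0,A)\Big).
\end{equation*}
Now use \eqref{opt}, with absolute constants $\alpha_1,\alpha_2$. \eproof

Let $Q\subset\R^{n-1}$ be a closed cube of side $\ell=\ell(Q)$, with edges
parallel to the axes. Let $\widehat Q$ be the part of $\Gamma$ above $Q$,
and $x_Q$ the point of $\Gamma$ above its center. Whenever $Q$ is
considered, $u$ is assumed to be a solution in $B_{4A\ell}(x_Q)$. Define
\begin{equation*}
\nu(Q)=1+\max_{x\in\widehat Q}N(x,A\ell).
\end{equation*}
Given an integer $k$, the \emph{children} of $Q$ are the $2^{k(n-1)}$
cubes of side $2^{-k}\ell$ into which $Q$ is divided. The following is a
version of the hyperplane lemma of \cite{lo,lmnn}.

\begin{lemma}\label{drift}
For every sufficiently large $k$ there are $\gamma\in(0,1)$, $C_0$ and
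$\eta>0$ such that
\begin{equation*}
2^{-k(n-1)}\sum_{Q'\text{ child of }Q}\nu(Q')
\le\gamma\,\nu(Q)+C_0(1+\lambda\ell).
\end{equation*}
\end{lemma}

\pf Rescale so that $\ell=1$ and $x_Q=0$, and write $\nu=\nu(Q)$. With
$\theta$ from Lemma~\ref{cauchy}, let $k$ satisfy
$\theta k/4\ge2(k_1+5)+1$. Put $\ve=2^{-k(n-1)-2}$. By \eqref{am}, every
child satisfies
\begin{equation}\label{child}
\nu(Q')\le(1+\ve)\nu+C(1+\lambda).
\end{equation}
This suffices if $\nu\le C'(1+\lambda)$, where $C'$ is a large constant
depending on $k$. Assume $\nu>C'(1+\lambda)$. We claim that some child has
$\nu(Q')\le\nu/2$. Together with \eqref{child}, this proves the lemma with
$\gamma=1-\ve$.

If the claim fails, each $\widehat{Q'}$ contains a point $x$ with
$N(x,2^{-k}A)>\nu/2-1$. For large $C'$, \eqref{am} then gives
$N(x,2^{-i}A)\ge\nu/4$ for $0\le i\le k$. Hence
\begin{equation*}
H(x,2^{-k}A)\le2^{-k\nu/4}H(x,A)\le2^{-k\nu/4}H(0,2A).
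\end{equation*}
The balls $B_{2^{-k}A}(x)$ cover $T_k$. By Lemma~\ref{cauchy},
\begin{equation*}
H(0,\tfrac1{16})\le e^{C_k(1+\lambda)}\,2^{-\theta k\nu/4}H(0,2A),
\end{equation*}
with a larger $C_k$. On the other hand, \eqref{am} gives
$N(0,2^{-i}A)\le2\nu$ for $0\le i\le k_1+4$, so
$H(0,2A)\le2^{2(k_1+5)\nu}H(0,\frac1{16})$. By the choice of $k$, we
obtain $2^\nu\le e^{C_k(1+\lambda)}$. This is impossible for large $C'$.
\eproof

\section{Nodal sets in boundary cubes}\label{sec5}

We begin with the behavior of flat solutions at the boundary. Put
$\kappa=2$ in the clamped case and $\kappa=0$ in the free case, and let
\begin{equation*}
\cP_0=\{cz_n^\kappa:\ c\in\R\},\qquad
\cP_1=\{z_n^\kappa\,l(z):\ l\text{ affine}\}.
\end{equation*}
These functions are set equal to zero for $z_n<0$. They are flat
solutions, and both spaces are invariant under dilations and horizontal
translations. For $0\ne f\in L^2(B_1)$ and $i=0,1$, define
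\begin{equation*}
E_i(f)=\frac{{\rm dist}(f,\cP_i)}{\|f\|_{B_1}},
\end{equation*}
where the distance is taken in $L^2(B_1)$.

Let $v$ be a flat solution in $B_1$, let $y_n=0$ and $|y|\le\frac14$, and
let $0<t\le\frac14$. The Taylor polynomial $P^i_y$ of $v$ at $y$, of
degree $\kappa+i$, belongs to $\cP_i$. Applying \eqref{flatreg} to $v-P$
with $P\in\cP_i$, we find
\begin{equation}\label{taylor}
\|P^i_y-P\|_{B_1}\le C\|v-P\|_{B_1},\qquad
\|(v-P^i_y)^{y,t}\|_{B_1}\le Ct^{\kappa+i+1}\|v-P\|_{B_1}.
\end{equation}
Since $\cP_i$ is a finite dimensional space of polynomials of degree at
most $\kappa+i$, we also have
$\|(P^i_y)^{y,t}\|_{B_1}\ge ct^{\kappa+i}\|P_y^i\|_{B_1}$. As $E_i\le1$,
it follows that
\begin{equation}\label{improve}
E_i(v^{y,t})\le C_1t\,\frac{{\rm dist}(v,\cP_i)}{\|P^i_y\|_{B_1}}
\qquad\text{if }P^i_y\ne0,
\end{equation}
with a constant $C_1\ge1$.

We now fix $k$ so that Lemma~\ref{drift} holds and $2^{-k}\le1/(4C_1)$.
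This also fixes $\gamma$ and $C_0$. For a cube $Q$ of side $\ell$, put
\begin{align*}
T(Q)&=\{x:\ x'\in Q,\ 0<x_n-g(x')\le\ell\},\\
W(Q)&=\{x:\ x'\in Q,\ 2^{-k}\ell<x_n-g(x')\le\ell\},\\
w(Q)&=\ell^{1-n}\,\Hm(Z(u)\cap W(Q)).
\end{align*}
Choose a point of $Q$ uniformly at random, and let $Q_j$ be the descendant
of $Q$ of generation $j$ that contains it. Thus $Q_0=Q$. The sets $W(Q')$,
with $Q'$ ranging over $Q$ and its descendants, cover $T(Q)$. Hence
\begin{equation}\label{sum}
\Hm(Z(u)\cap T(Q))\le\ell^{n-1}\sum_{j\ge0}\E\,w(Q_j).
\end{equation}

\begin{lemma}\label{whit}
Let $B_Q$ be the ball of radius $A\ell/4$ centered at
$x_Q+\frac12A\ell e_n$. If $\eta$ is small, then
\begin{equation*}
w(Q)\le C\Big(1+\lambda\ell+\log\frac{H(x_Q,A\ell)}{\|u\|_{B_Q}}\Big)
\le C(\nu(Q)+\lambda\ell).
\end{equation*}
\end{lemma}

\pf Rescale so that $\ell=1$ and $x_Q=0$. For small $\eta$, the set
$O=B_A\cap\{x_n>2^{-k-2}\}$ lies in $\Omega_g$, and $W(Q)$ lies in its
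compact subset $[-\frac12,\frac12]^{n-1}\times[2^{-k-1},2]$. The first
inequality is now \eqref{zeros}. By \eqref{inout} with $r=A/2$,
\begin{equation*}
\theta\log\frac{H(0,2A)}{\|u\|_{B_Q}}\le
\log\frac{H(0,2A)}{H(0,A/2)}+C(1+\lambda).
\end{equation*}
By \eqref{am}, the right side is at most $C(\nu(Q)+\lambda)$. \eproof

Lemmas~\ref{drift} and~\ref{whit} alone allow each generation to
contribute a constant to \eqref{sum}. To sum the series we must show that
the nodal set becomes sparse at small scales. A single profile
$z_n^\kappa$ is not enough for this, because $z_n^{\kappa+1}$ is also a
flat solution. This is why we work with both $\cP_0$ and $\cP_1$. The
iteration by compactness below is in the manner of \cite{al}.

Put $E_i(Q)=E_i(u^{x_Q,A\ell})$. Given $\ve_0,\ve_1,\eta>0$, we call $Q$
\emph{small} if $\lambda\ell(Q)\le\eta$, and we let $\cC_i$ be the class
of small cubes with $E_i(Q)\le\ve_i$.

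\begin{lemma}\label{classes}
For every $R\ge1$ there are $\ve_0,\ve_1,\eta>0$, a constant $C_2$ and an
integer $J\ge1$ such that the following hold.
\begin{itemize}
\item[\rm(a)] The children of a cube in $\cC_i$ belong to $\cC_i$, for
$i=0,1$.
\item[\rm(b)] $w(Q)=0$ for $Q\in\cC_0$, and $w(Q)\le C_2$ for $Q\in\cC_1$.
\item[\rm(c)] If $Q\in\cC_1$ and $w(Q)>0$, then $Q$ has a descendant of
generation $J$ in $\cC_0$.
\item[\rm(d)] If $Q$ is small and $\nu(Q)\le R$, then $Q$ has a descendant
of generation $J$ in $\cC_1$.
\end{itemize}
\end{lemma}

\pf Let $f$ be $u^{x_Q,A\ell}$, normalized so that $\|f\|_{B_1}=1$. In the
rescaled coordinates $Q$ becomes a fixed cube
$Q_*\subset B_{1/4}\cap\{z_n=0\}$. We argue by contradiction, along
sequences of solutions and cubes with $\eta\to0$. By Lemma~\ref{compact}
we may assume that the normalized functions $f_j$ converge to a flat
solution $v$ in $B_1$.

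Suppose $v\ne0$. Consider a descendant $Q'$ of fixed generation $m\ge1$
and in a fixed position, with rescaled center $y\in Q_*$. Along the
sequence, $E_i(Q')$ converges to $E_i(v^{y,2^{-km}})$. Since $P^i_y$
depends continuously on $y$, \eqref{improve} yields the following.
\begin{itemize}
\item[$(*)$] If $P^i_y\ne0$ for some $y\in Q_*$ and $\ve>0$, then there is
$m$ such that, for all large $j$, some descendant $Q'$ of generation $m$
has $E_i(Q')\le\ve$.
\end{itemize}

We first show that (a) holds for any sufficiently small fixed $\ve_i$,
once $\eta$ is small enough. If $E_i(f_j)\le\ve_i$, then in the limit
there is $P\in\cP_i$ with $\|P\|_{B_1}\ge1-\ve_i$ and
$\|v-P\|_{B_1}\le\ve_i$. By \eqref{taylor}, $\|P^i_y\|_{B_1}\ge\frac12$
for all $y\in Q_*$. By \eqref{improve} and the choice of $k$,
\begin{equation*}
E_i(v^{y,2^{-k}})\le2C_12^{-k}\ve_i\le\ve_i/2 .
\end{equation*}
So all children belong to $\cC_i$ for large $j$, which proves (a). In (c)
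and (d) it is now enough to find a descendant of generation at most $J$.

Suppose that $E_i(f_j)\to0$ and that $w>0$ for each cube of the sequence.
Then $v\in\cP_i$ and $\|v\|_{B_1}=1$. The rescaled sets $W(Q)$ stay in a
compact subset of $B_1^+$, where the convergence is uniform. Hence $v$ has
a zero with $z_n>0$. For $i=0$ this is impossible, which proves the first
half of (b) for small $\ve_0$. Fix such an $\ve_0$.

For $i=1$ we have $v=z_n^\kappa l(z)$, where the affine function $l\ne0$
has a zero with $z_n>0$. Thus $l$ is not a multiple of $z_n$, and
$l(y)\ne0$ for some $y\in Q_*$. At this point
$P^0_y=l(y)z_n^\kappa\ne0$. By $(*)$, the $j$th cube cannot lack, for
every $j$, a descendant of generation at most $j$ with $E_0\le\ve_0$.
This proves (c) for small $\ve_1$ and large $J$.

All $P\in\cP_1$ satisfy $\|P\|_{B_{1/4}(e_n/2)}\ge c\|P\|_{B_1}$. So, if
$\ve_1$ is small, $\|u\|_{B_Q}\ge\frac c2H(x_Q,A\ell)$ for $Q\in\cC_1$.
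The second half of (b) follows from Lemma~\ref{whit}. Fix $\ve_1$.

Finally, if $\nu(Q)\le R$, then $\|f_j\|_{B_2}\le2^R$. The convergence now
holds in $L^2(B_1)$, and $v\ne0$. Suppose that $P^1_y=0$ for all
$y\in Q_*$. By \eqref{bc1} or \eqref{bc2}, the functions $v$,
$\partial_nv$, $\partial_n^2v$ and $\partial_n^3v$ all vanish on $Q_*$.
The extension of $v$ by zero is then biharmonic across the interior of
$Q_*$, so $v=0$ by analyticity. This contradiction shows that $(*)$
applies with $i=1$. Hence (d) holds after increasing $J$. \eproof

\begin{lemma}\label{finite}
In the situation of Lemma~\ref{classes}, put $p=2^{-kJ(n-1)}$. Then
\begin{equation*}
\sum_{j\ge0}\E\,w(Q_j)\le C_2J/p\qquad\text{for every }Q\in\cC_1 .
\end{equation*}
\end{lemma}

\pf Put $S_m(Q)=\sum_{0\le j<m}\E\,w(Q_j)$, with $S_m=0$ for $m\le0$. By
(a) and (b), $S_m$ vanishes on $\cC_0$, and all descendants of
$Q\in\cC_1$ lie in $\cC_1$. We show by induction on $m$ that
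$S_m\le C_2J/p$ on $\cC_1$. If $w(Q)=0$, then
$S_m(Q)=\E\,S_{m-1}(Q_1)$, and the bound follows. If $w(Q)>0$, then
$Q_J\in\cC_0$ with probability at least $p$, by (c). Therefore
\begin{equation*}
S_m(Q)\le C_2J+\E\,S_{m-J}(Q_J)\le C_2J+(1-p)C_2J/p=C_2J/p .
\end{equation*}
\eproof

\section{Proof of Theorem \ref{main}}\label{sec6}

With $\gamma$ and $C_0$ from Lemma~\ref{drift}, put
\begin{equation*}
C_3=\frac{2C_0}{1-\gamma},\qquad R=\frac{2C_3}{1-\gamma}.
\end{equation*}
Apply Lemma~\ref{classes} with this $R$, and let $J$ and $p$ be as above.
Let $\eta_0\le1$ be so small that all the preceding lemmas apply with
$\eta=\eta_0$. It depends only on $n$ and $\mu$. Constants may now depend
on $\Omega$. Recall that $\lambda\ge1$.

We first treat the interior. Cover $\partial\Omega$ by finitely many balls
$B_r(x)$, $x\in\partial\Omega$, such that $\Omega$ is given in $B_{4r}(x)$
by a graph with Lipschitz constant at most $\eta_0$. Let $K\subset\Omega$
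be a compact set that contains the uncovered part of $\Omega$ and, in the
respective coordinates, the balls $B_{r/2}(x+re_n)$. By \eqref{inout},
\begin{equation*}
\|u\|_\Omega\le e^{C\lambda}\|u\|_K^\theta\|u\|_\Omega^{1-\theta},
\end{equation*}
so $\|u\|_K\ge e^{-C\lambda}\|u\|_\Omega$. Then \eqref{prop} gives, for
every fixed ball $B\Subset\Omega$,
\begin{equation}\label{low}
\|u\|_B\ge e^{-C_B\lambda}\|u\|_\Omega .
\end{equation}
By \eqref{zeros}, the part of $Z(u)$ in any fixed compact subset of
$\Omega$ has measure at most $C\lambda$.

Finitely many sets $T(Q)$, each taken in its own coordinates, cover the
part of $\Omega$ near $\partial\Omega$. We choose them so that
$B_{4A\ell(Q)}(x_Q)$ lies in the corresponding coordinate neighborhood.
Fix one such cube $Q$, and write $\nu_j=\nu(Q_j)$ and
$\ell_j=2^{-kj}\ell(Q)$. By \eqref{sum}, it remains to prove that
\begin{equation}\label{goal}
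\sum_{j\ge0}\E\,w(Q_j)\le C\lambda .
\end{equation}
All the balls $B_{A\ell_0}(x)$ with $x\in\widehat Q$ contain the ball
$B_{\ell_0/2}(x_Q+\ell_0e_n)\Subset\Omega$. Hence $\nu_0\le C\lambda$ by
\eqref{low}.

Let $j_0$ be the first index with $\lambda\ell_{j_0}\le\eta_0$. Then
$j_0\le C(1+\log\lambda)$. Lemma~\ref{drift} gives
$\E\nu_{j+1}\le\gamma\E\nu_j+C_0(1+\lambda\ell_j)$, and so
\begin{equation}\label{early}
\sum_{j\le j_0+J}\E\nu_j\le\frac1{1-\gamma}\Big(\nu_0
+C_0\sum_{j<j_0+J}(1+\lambda\ell_j)\Big)\le C\lambda .
\end{equation}
By Lemma~\ref{whit}, the terms with $j<j_0$ contribute at most $C\lambda$
to \eqref{goal}.

Now let $j\ge j_0$, so that $Q_j$ is small. Put $I_j=0$ if $Q_j\in\cC_1$
and $I_j=1$ otherwise. By Lemma~\ref{classes}(a), $I_j$ is nonincreasing
in $j$. Conditioning on the first index $j\ge j_0$ with $I_j=0$ and using
Lemma~\ref{finite}, we get
\begin{equation}\label{late}
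\sum_{j\ge j_0}\E\big[(1-I_j)w(Q_j)\big]\le C_2J/p .
\end{equation}

For the remaining terms put $Y_j=(\nu_j+C_3/p)I_j$. We claim that
\begin{equation}\label{lyap}
\E[Y_{j+J}\mid Q_j]\le Y_j-\tfrac12(1-\gamma)\nu_jI_j,\qquad j\ge j_0 .
\end{equation}
Both sides vanish if $I_j=0$, so let $I_j=1$. Since $\lambda\ell_j\le1$,
iteration of Lemma~\ref{drift} gives
$\E[\nu_{j+J}\mid Q_j]\le\gamma\nu_j+C_3$. If $\nu_j>R$, then
$C_3\le\frac12(1-\gamma)\nu_j$, and \eqref{lyap} follows. If $\nu_j\le R$,
then $I_{j+J}=0$ with conditional probability at least $p$, by
Lemma~\ref{classes}(d). In this case
\begin{equation*}
\E[Y_{j+J}\mid Q_j]\le\gamma\nu_j+C_3+(1-p)C_3/p=\gamma\nu_j+C_3/p ,
\end{equation*}
which again gives \eqref{lyap}.

Take expectations in \eqref{lyap} and sum over $j\ge j_0$. The sum
telescopes, and \eqref{early} yields
\begin{equation*}
\sum_{j\ge j_0}\E[\nu_jI_j]\le\frac2{1-\gamma}\sum_{j=j_0}^{j_0+J-1}\E Y_j
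\le C\lambda .
\end{equation*}
By Lemma~\ref{whit}, $w(Q_j)\le C\nu_j$ for $j\ge j_0$. Together with
\eqref{late}, this proves \eqref{goal} and hence the theorem. \eproof

\end{document}
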